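\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\title{All harmonic tori factor through generalised Jacobi varieties.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Gr}{Gr_{k,n}}
\newcommand{\caA}{\mathcal{A}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\caH}{\mathcal{H}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caM}{\mathcal{M}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\pol}{pol}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}
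\maketitle

\section{Introduction.}

There are two established sources of harmonic maps from a 2-torus $T$ into a compact symmetric space. The first is the theory of maps of finite type. Burstall, Ferus, Pedit and Pinkall \cite{BFPP} proved that a harmonic torus $\varphi$ is of finite type when $\partial\varphi/\partial z$ lies in a single semisimple orbit. Related methods give all harmonic tori in $S^3$ \cite{Hit} and the non-isotropic ones in $S^n$ and $\CP^n$ \cite{Bur,McI1}, and have been applied to $\HP^2$ and $\HP^3$ \cite{Uda}. The second source is Uhlenbeck's operation of adding unitons to a constant map \cite{Uhl}. These do not exhaust the possibilities: Pacheco \cite{Pac} found harmonic tori in $\HP^n$ of neither kind. To our knowledge there has been no description of all the harmonic tori in $U_n$ or in a general Grassmannian. The problem is surveyed in \cite{OU}, and more recent work can be found in \cite{APW,PW}.

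Our starting point is the construction of McIntosh \cite{McI}. From a smooth spectral curve he produces harmonic (and pluri-harmonic) maps into Grassmannians and projective unitary groups in the form $\psi\circ\gamma$, where $\gamma$ is a homomorphism into a generalised Jacobi variety and $\psi$ is rational. He expected this to account for the tori of semisimple finite type, and noted that in higher rank there was no good criterion for recognising them. We will prove that a factorisation of this kind needs no hypothesis at all. \emph{Every} harmonic map $T\to U_n$ is a composite
\[
T\stackrel{\gamma}{\longrightarrow}J\stackrel{\psi}{\dashrightarrow}GL_n(\C),
\]
where $J$ is the generalised Jacobian of a complete curve, $\gamma$ is a homomorphism, and $\psi$ is a rational map which is regular along $\gamma(T)$ (theorem \ref{th:factor}). This covers every compact Lie group, by a faithful representation, and every compact symmetric space, after composing with its Cartan map.

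Two other results lead to this one. Theorem \ref{th:finite} says that a harmonic torus in a compact Lie group or symmetric space $N$ is of finite type \emph{if and only if} the holomorphic bundle $\varphi^*TN\otimes\C$ is semistable. It also says that McIntosh's construction for the unitary group gives all tori of finite type, semisimple or not, once it is extended to singular and reducible curves and to general directions over $\lambda=0$.

Theorem \ref{th:unitons} says that every harmonic torus in $U_n$ is obtained from one of finite type by adding at most $r$ unitons, where $r$ is no greater than the rank of the nilpotent part of $\varphi^{-1}\partial\varphi/\partial z$. In particular $n-1$ unitons suffice, and $\min(2k,n-1)$ suffice for the Grassmannian $\Gr$ of $k$-planes in $\C^n$, $k\leq n/2$. Both bounds are sharp. The case $r=0$ is the theorem of \cite{BFPP}. For tori of finite uniton number the two bounds are those of Uhlenbeck \cite{Uhl} and Dong--Shen \cite{DS}.

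The reason semistability matters is that a semistable bundle of degree zero on an elliptic curve has a $\db$-operator with constant coefficients, and this persists under deformation. So near $\lambda=0$ the whole loop of flat connections can be given constant coefficients. This controls the holonomy at $\lambda=0,\infty$ well enough to make its commutant algebraic, which produces the spectral curve. The use of holonomy goes back to Hitchin \cite{Hit}. When the bundle is unstable its energy can be lowered by a uniton, an idea due to Valli \cite{Val1,Val2} (see also \cite{BR}, and compare Langton's semistable reduction \cite{Lan}). That argument only bounds the number of steps in terms of the energy, and the sharp bound comes from a separate estimate for pseudo-differential operators.

Section 2 describes the Jacobians we need. Sections 3, 4 and 5 prove the three theorems in turn.

\subsection{Spectral data.}

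Write $T=\C/\Gamma$, $\partial=\partial/\partial z$ and $\db=\partial/\partial\bar z$. For a map $\varphi$ from $T$ or $\C$ into $U_n$ set $A=\frac12\varphi^{-1}\partial\varphi$ and
\begin{equation}\label{eq:D}
D=\partial+(1-\lambda^{-1})A,\qquad \bar D=\db-(1-\lambda)A^*.
\end{equation}
By \cite{Uhl}, $\varphi$ is harmonic precisely when these commute for all $\lambda\in\C^\times$. In that case $A$ is a holomorphic endomorphism of the bundle $E=(\C^n,\db-A^*)$, which has degree zero over $T$. We embed $\Gr$ in $U_n$ by $\alpha\mapsto\pi_\alpha-\pi_\alpha^\perp$, where $\pi_\alpha$ is orthogonal projection.

For a matrix function of $\lambda$ put $\xi^\dagger(\lambda)=\xi(\bar\lambda^{-1})^*$. A \emph{polynomial Killing field} is a function $\xi=\sum_{|j|\leq d}\xi_j(z)\lambda^j$ of $z\in\C$ which commutes with $D$ and $\bar D$, vanishes at $\lambda=1$ and has $\xi^\dagger=-\xi$. The map is of \emph{finite type} if there is one with $d\geq1$ and $\xi_{-d}=A$. Up to normalisation this is the definition in \cite{BFPP}. For a compact group $G$ one asks that the $\xi_j$ lie in $\fg^\C$. A compact symmetric space will be written $G/K$, with $G$ its group of transvections and $\tau$ the involution. A map into it is of finite type when its composite with the totally geodesic Cartan map $xK\mapsto\tau(x)x^{-1}$ is.

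By \emph{spectral data} $(X,\lambda,\caL,B,C)$ we mean the following. First, $X$ is a reduced complete curve, $\lambda:X\to\P^1$ is a finite map of degree $n$, and $\caL$ is a torsion-free sheaf of rank one with a trivialisation $\lambda_*\caL\simeq\caO^n$. This makes $\caA=\lambda_*\caO_X$ a sheaf of commuting matrices, and the reality condition is $\caA^\dagger=\caA$. Second, $B$ and $C$ are holomorphic germs of $\caA$ at $\lambda=0$. They prescribe the direction of motion in the Jacobian through
\begin{equation}\label{eq:c}
c(z)=\exp(z\lambda^{-1}C+\bar zB).
\end{equation}
In \cite{McI} the curve is smooth and $\lambda^{-1}C$ has simple poles at chosen points over $\lambda=0$.

\smallskip\noindent
{\bf Notation.} Set $\kappa=\pi/\mathrm{area}(T)$. The characters of $T$ are $\exp(k\bar z-\bar kz)$ for $k\in\kappa\Gamma$, and $\db$ multiplies this character by $k$. We fix a set $\Delta\ni0$ of representatives for $\C/\kappa\Gamma$. For a constant matrix $B$, $E_B$ is the trivial smooth bundle over $T$ with holomorphic structure $\db+B$.

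\section{The generalised Jacobi varieties.}

Fix spectral data and an integer $m\geq0$. Let $Z\subset X$ be the scheme-theoretic preimage of the divisor $(1)+(-1)+m(0)+m(\infty)$, and let $X_m$ be obtained by contracting $Z$ to a point, so that its functions are those which are constant on $Z$. This is a reduced connected complete curve. A line bundle over it is a line bundle over $X$ with a trivialisation over $Z$. Its generalised Jacobian $J(X_m)$ is the identity component of its Picard group, and there is a Poincar\'e bundle over $X_m\times J(X_m)$ (see \cite[Ch.~8, 9]{BLR}).

For $L\in J(X_m)$ the vector bundle $F_L=\lambda_*(\caL\otimes L)$ has rank $n$ and degree zero, and is trivialised over our divisor. Let $U\subset J(X_m)$ be the Zariski open set where $F_L$ is a trivial bundle. For $L\in U$ there is a unique global frame of $F_L$ equal to $I$ at $\lambda=1$. Its restrictions to the rest of the divisor are matrices
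\[
\psi_{-1}(L)\in GL_n(\C),\quad \psi_0(L)\in GL_n(\C[\lambda]/\lambda^m),\quad
\psi_\infty(L)\in GL_n(\C[\lambda^{-1}]/\lambda^{-m}).
\]
They are unchanged when the trivialisation of $L$ is scaled by a constant. They are regular functions on $U$, because by base change the spaces $H^0(F_L)$ form an algebraic vector bundle over $U$ on which the restriction maps are algebraic.

Define $\gamma(z)$ to be the line bundle whose sections are triples $(s,s_0,s_\infty)$, defined respectively over $\C^\times$, near $\lambda=0$ and near $\lambda=\infty$, with
\begin{equation}\label{eq:glue}
s=c(z)s_0,\qquad s=(c(z)^\dagger)^{-1}s_\infty
\end{equation}
on the overlaps. It is trivialised over $Z$ by $s$ at $\pm1$, $s_0$ at $0$ and $s_\infty$ at $\infty$. The cocycle is the exponential of one which is real linear in $z$, so $\gamma:\C\to J(X_m)$ is a homomorphism.

The next result adapts the construction of \cite{McI} to our data (cf.\ also \cite{BP}).

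\begin{prop}\label{pp:construct}
The image of $\gamma$ lies in $U$, and $\psi_{-1}\circ\gamma:\C\to U_n$ is a harmonic map of finite type. There is a smooth matrix $g(z,\lambda)$, holomorphic and invertible near $\lambda=0$, for which
\begin{equation}\label{eq:normal}
gDg^{-1}=\partial+\lambda^{-1}C,\qquad g\bar Dg^{-1}=\db+B.
\end{equation}
Moreover $\psi_0\circ\gamma$ and $\psi_\infty\circ\gamma$ are the truncations of $g$ and $(g^\dagger)^{-1}$.
\end{prop}
{\bf Proof.} Sections of $F_{\gamma(z)}$ are $\C^n$-valued triples satisfying (\ref{eq:glue}). For two global sections $s,s'$ the factors $c(z)$ cancel in $s'^\dagger s$, so this function is holomorphic on $\P^1$ and hence constant. A section vanishing at $\lambda=1$ therefore vanishes on the unit circle, and is zero. As $F_{\gamma(z)}$ has degree zero it must be trivial.

Let $(\Phi,g,g_\infty)$ be its frame with $\Phi=I$ at $\lambda=1$. This is real analytic in $z$, since the cocycle is holomorphic in $z,\bar z$ taken as independent variables. We have just seen that $\Phi^\dagger\Phi$ is constant, so it is $I$ and $g_\infty=(g^\dagger)^{-1}$. From $\Phi=cg$ we see that at $\lambda=0$ the matrix $\Phi^{-1}\partial\Phi$ has at most a simple pole, while $\Phi^{-1}\db\Phi=-(\Phi^{-1}\partial\Phi)^\dagger$ has none. Both vanish at $\lambda=1$. So they have the form in (\ref{eq:D}), the map $\Phi|_{\lambda=-1}=\psi_{-1}\circ\gamma$ is harmonic, and (\ref{eq:normal}) holds.

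Choose an algebraic section $y$ of $\caA$ over the affine line with $y(0)=-C(0)$. The matrix $\tilde y=\Phi^{-1}y\Phi$ commutes with $D$ and $\bar D$. It equals $g^{-1}yg$ near $0$ and $g_\infty^{-1}yg_\infty$ near $\infty$. So it is a polynomial in $\lambda$ of the same degree as $y$, and its constant term is $A$ by (\ref{eq:normal}). For $d$ large put $y'=\lambda^{-d}(1-\lambda)\tilde y$. Then $\xi=y'-y'^\dagger$ is a polynomial Killing field with $\xi_{-d}=A$. $\Box$

\subsection{Singularisations of the torus.}

Unitons will be accounted for by the Jacobian of a second curve, made from $T$ itself. Let $\sigma,\zeta,\wp$ be the Weierstrass functions of $\Gamma$. By Legendre's relation there is a constant $\eta$ with $\zeta(z+\omega)-\zeta(z)=\eta\omega+\kappa\bar\omega$ for all $\omega\in\Gamma$.

\begin{lem}\label{lem:elliptic}
Let $B$ be a constant matrix with eigenvalues in $\Delta$. There is a curve $T'$, obtained by giving $T$ some nodes and a cusp, and a homomorphism $\gamma':T\to J(T')$, with the following property. Any holomorphic subbundle $W\subset E_B$, viewed as a map into a Grassmannian, equals $w\circ\gamma'$ for a morphism $w$ on $J(T')$. Each value of $w$ is the image of some $W(z)$ under an invertible polynomial in $B$.
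\end{lem}
{\bf Proof.} We use the description of a generalised Jacobian by the periods of its regular differentials \cite[Ch.~V]{Ser}. Let $b_1,\ldots,b_l$ be the non-zero eigenvalues of $B$. Choose distinct points $P_j,Q_j\neq0$ of $T$ with $Q_j-P_j=b_j/\kappa$. When $P_j$ is identified with $Q_j$ the regular differentials are spanned by $dz$ and
\[
\bigl(\zeta(z-P_j)-\zeta(z-Q_j)-\eta b_j/\kappa\bigr)dz.
\]
The latter has residues $\pm1$, and period $b_j\bar\omega$ modulo $2\pi i$ along $\omega$. For a cusp at $0$ they are spanned by $dz$ and $-\kappa^{-1}(\wp+\eta)dz$, which has period $\bar\omega$.

Let $T'$ have all these singularities. Its Jacobian is the fibre product over $T$ of the individual ones, so
\[
J(T')=(\C\times H)/\{(\omega,\epsilon(\omega)):\omega\in\Gamma\},\qquad
\epsilon(z)=(e^{b_1\bar z},\ldots,e^{b_l\bar z},\bar z),
\]
and it is an algebraic principal bundle over $T$ for $H=(\C^\times)^l\times\C$. Put $\gamma'(z)=[z,\epsilon(z)]$.

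Let $(t_1,\ldots,t_l,u)\in H$ act by $t_j\exp(u(B-b_j))$ on the generalised eigenspace for $b_j$, where $b_0=0$ and $t_0=1$. This is an algebraic action by polynomials in $B$, in which $\epsilon(z)$ acts as $e^{\bar zB}$. Since $e^{\bar zB}W(z)$ is holomorphic in $z$, the formula $w[z,h]=h^{-1}e^{\bar zB}W(z)$ defines a holomorphic map on $J(T')$, and $w\circ\gamma'=W$. Being $H$-equivariant, $w$ is a holomorphic section of the associated Grassmann bundle over $T$. It is therefore algebraic by GAGA. $\Box$

\section{Harmonic tori of finite type.}

For $\varphi:T\to N$ we give $\varphi^*TN\otimes\C$ the holomorphic structure defined by the Levi-Civita connection.

\begin{thm}\label{th:finite}
(i) For a harmonic map $\varphi:T\to U_n$ the following are equivalent:
\begin{itemize}
\item[(a)] $\varphi$ is of finite type;
\item[(b)] $E$ is semistable;
\item[(c)] $\varphi=\varphi(0)\,\psi_{-1}\circ\gamma$ for some spectral data with $\gamma$ trivial on $\Gamma$.
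\end{itemize}
(ii) A harmonic map $\varphi$ from $T$ into a compact Lie group or compact symmetric space $N$ is of finite type if and only if $\varphi^*TN\otimes\C$ is semistable.
\end{thm}

We begin with a standard consequence of Atiyah's classification.

\begin{lem}\label{lem:atiyah}
For a holomorphic bundle of degree zero over $T$ the following are equivalent: it is semistable; it is isomorphic to some $E_B$ where $B$ has eigenvalues in $\Delta$; it admits a holomorphic connection.
\end{lem}
{\bf Proof.} The indecomposable summands of a semistable bundle have degree zero. By \cite{Ati} each is a line bundle of degree zero, that is, some $E_b$ with $b\in\Delta$, tensored with the unique indecomposable bundle of that rank and degree zero having a non-zero section. The latter is $E_B$ for a nilpotent Jordan block $B$. Indeed, by Fourier series the endomorphisms of this bundle are the polynomials in $B$, so it is indecomposable. Next, $E_B$ has the holomorphic connection $\partial$. Finally, a holomorphic connection is flat with commuting holonomy. The bundle then has a filtration whose quotients are line bundles of degree zero, so it is semistable. $\Box$

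\begin{lem}\label{lem:normal}
Suppose $E$ is semistable. For some $\varepsilon>0$ there are commuting holomorphic matrices $B(\lambda),C(\lambda)$ on $|\lambda|<\varepsilon$, with the eigenvalues of $B(0)$ in $\Delta$, and a smooth invertible $g$ on $T\times\{|\lambda|<\varepsilon\}$, holomorphic in $\lambda$, satisfying (\ref{eq:normal}) and $g(0,\lambda)=I$. For each such $\lambda$, all solutions on $T$ of $\db u+[B(\lambda),u]=0$ are constant.
\end{lem}
{\bf Proof.} By lemma \ref{lem:atiyah} we may change gauge so that $\bar D=\db+B_0$ at $\lambda=0$, with $B_0$ constant and its eigenvalues in $\Delta$. For each non-zero $k\in\kappa\Gamma$ the operator $k+\ad B_0$ is invertible, with inverse of size $O(|k|^{-1})$. Consider the holomorphic map
\[
(u,B)\mapsto e^{-u}\db e^u+e^{-u}Be^u
\]
into the Sobolev space $H^2$ of matrix functions on $T$, where $u\in H^3$ has mean zero and $B$ is constant. Its derivative at $(0,B_0)$ is $(u,b)\mapsto\db u+[B_0,u]+b$, which is an isomorphism by Fourier series. The inverse function theorem gives $u(\lambda)$ and $B(\lambda)$, holomorphic for small $\lambda$, such that $g=e^u$ satisfies the second equation in (\ref{eq:normal}). By elliptic regularity $g$ is smooth.

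For small $\lambda$ all the operators $k+\ad B(\lambda)$, $k\neq0$, remain invertible, which proves the last assertion. Now $gDg^{-1}=\partial+\lambda^{-1}C$ with $C(z,\lambda)$ holomorphic in $\lambda$, and $[D,\bar D]=0$ says that $\db C+[B,C]=0$. So $C$ is independent of $z$ and commutes with $B$. To finish, replace $g$ by $g(0,\lambda)^{-1}g$ and conjugate $B,C$ accordingly. $\Box$

\begin{prop}\label{pp:curve}
Suppose $E$ is semistable and let $g,B,C$ be as in lemma \ref{lem:normal}. Then $B,C$ belong to spectral data for which $\gamma:\C\to J(X_m)$ is trivial on $\Gamma$ for every $m$. Proposition \ref{pp:construct} applied to this data returns $\varphi(0)^{-1}\varphi$ and $g$.
\end{prop}
{\bf Proof.} Let $\Phi(z,\lambda)$ be the solution on $\C\times\C^\times$ of
\[
\Phi^{-1}d\Phi=(1-\lambda^{-1})A\,dz-(1-\lambda)A^*d\bar z,\qquad \Phi(0,\lambda)=I.
\]
Then $\Phi^\dagger\Phi=I$, $\Phi(z,1)=I$ and $\Phi(z,-1)=\varphi(0)^{-1}\varphi(z)$. For $0<|\lambda|<\varepsilon$ we have $\Phi=cg$. The holonomy matrices $M_\omega=\Phi(\omega,\cdot)$, $\omega\in\Gamma$, commute with each other. They equal $I$ at $\lambda=\pm1$, $c(\omega)$ near $0$, and $(c(\omega)^\dagger)^{-1}$ near $\infty$.

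Let $0<|\lambda|<\varepsilon$. If a matrix $\xi$ commutes with every $M_\omega(\lambda)$, then $u=c(z)^{-1}\xi c(z)$ is periodic and satisfies $\db u+[B,u]=0$. So $u$ is constant, and $\xi$ commutes with $B(\lambda)$ and $C(\lambda)$. The converse is clear. Hence the commutant of the holonomy over $\C^\times$, that of $B,C$ near $0$, and that of $B^\dagger,C^\dagger$ near $\infty$ fit together into a coherent analytic subsheaf $\caK\subset\End(\caO^n)$ over $\P^1$. It is algebraic by GAGA, and $\caK^\dagger=\caK$.

At a general point $\lambda_0$ of the unit circle, the fibre of $\caK$ is the commutant of the commuting unitary matrices $M_\omega(\lambda_0)$. So it contains a Hermitian matrix with distinct eigenvalues. Take a rational section $h_0$ of $\caK$ with this value and set $h=h_0+h_0^\dagger$. Then $\C(\lambda)[h]$ is a product of fields of total degree $n$, and is its own commutant.

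Let $\caA\subset\End(\caO^n)$ be the sheaf of matrices commuting with $h$. It is coherent, commutative, reduced and $\dagger$-invariant. Put $X=\mathrm{Spec}\,\caA$ and let $\caL$ be the $\caA$-module $\caO^n$, which is torsion-free of rank one. Since $h$ lies in $\caK$, the matrices $B$, $C$ and $M_\omega^{\pm1}$ are holomorphic sections of $\caA$ on their domains. So we have spectral data. The triple $(M_\omega,I,I)$ is a nowhere vanishing section of $\gamma(\omega)$ equal to $1$ on $Z$, whence $\gamma(\omega)$ is trivial. Lastly, $(\Phi,g,(g^\dagger)^{-1})$ is the normalised frame of $F_{\gamma(z)}$. $\Box$

\medskip\noindent
{\bf Proof of Theorem \ref{th:finite}.} (i) Proposition \ref{pp:curve} shows that (b) implies (c), and proposition \ref{pp:construct} that (c) implies (a). Assume (a). The polynomial Killing fields of degree at most $d$ form a finite dimensional real vector space, with squared norm $\int_{|\lambda|=1}|\xi|^2$ independent of $z$. Translation by $\Gamma$ acts isometrically and preserves the non-empty affine subspace $\xi_{-d}=A$. The shortest element $\xi$ of that subspace is therefore periodic. The operator $D+\lambda^{d-1}\xi$ commutes with $\bar D$ and has no pole at $\lambda=0$. Its value there is a holomorphic connection on $E$, and (b) follows from lemma \ref{lem:atiyah}.

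(ii) First let $N=G$ be a group. In the left trivialisation the Levi-Civita connection pulls back to $d+\frac12\ad(\varphi^{-1}d\varphi)$. So $\varphi^*TG\otimes\C$ is the bundle $E$ of the harmonic map $\Ad\varphi:T\to U(\fg^\C)$. By (i) it is enough to show that $\varphi$ is of finite type if and only if $\Ad\varphi$ is. In one direction apply $\ad$ to the Killing field. In the other, apply the orthogonal projection of $\End\fg^\C$ onto $\ad\fg^\C\simeq[\fg,\fg]^\C$, which is real and $G$-equivariant. This gives a polynomial Killing field for $\varphi$ with $\xi_{-d}=A-A'$, where $A'$ is the central component of $A$. But $A'$ is holomorphic, hence constant, so we may add $\lambda^{-d}(1-\lambda)A'$ and its conjugate.

Now let $N=G/K$ with $\fg=\fk+\fm$, so that $\fk=[\fm,\fm]$. If $F$ is a local frame for $\varphi$, its Cartan image $\tilde\varphi=\tau(F)F^{-1}$ satisfies $\frac12\tilde\varphi^{-1}d\tilde\varphi=-\Ad F\,(F^{-1}dF)_\fm$. It follows that $\tilde\varphi^*TG\otimes\C$ is the sum $[\fk]\oplus[\fm]$ of the bundles associated to $\fk^\C$ and $\fm^\C$, with their canonical connections. Here $[\fm]=\varphi^*TN\otimes\C$. Both summands are complexifications, so they have degree zero. If the sum is semistable then so is $[\fm]$. Conversely, if $[\fm]$ is semistable then so is $\Lambda^2[\fm]$, by lemma \ref{lem:atiyah}. The bracket makes $[\fk]$ a degree zero quotient of this, so $[\fk]$ and the sum are semistable. $\Box$

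\smallskip\noindent
{\em Remark.} For a map into $\Gr$, viewed as a subbundle of $T\times\C^n$, we have $E=\varphi\oplus\varphi^\perp$. So it is of finite type exactly when $\varphi$ and $\varphi^\perp$ are both semistable of degree zero.

\section{Reduction to finite type.}

A \emph{uniton} for a harmonic map $\varphi:T\to U_n$ is an $A$-invariant holomorphic subbundle $\alpha\subset E$. Adding it gives the harmonic map $\varphi(\pi_\alpha-\pi_\alpha^\perp)$ \cite{Uhl}.

The characteristic polynomial of $A$ is holomorphic on $T$, hence constant. For an eigenvalue $a$ of multiplicity $n_a$, write the generic rank of $A-a$ as $n-n_a+r_a$. Thus $r_a\leq n_a-1$ is the generic rank of the nilpotent part of $A$ on that generalised eigenspace. Set $r(\varphi)=\max_ar_a$.

\begin{thm}\label{th:unitons}
Every harmonic map $\varphi:T\to U_n$ is obtained from a harmonic map $T\to U_n$ of finite type by adding at most $r(\varphi)\leq n-1$ unitons. If $\varphi$ takes values in $\Gr$, $k\leq n/2$, then $r(\varphi)\leq\min(2k,n-1)$, and all the maps in the sequence can be taken to lie in Grassmannians of $\C^n$. For every $T$, $n$ and $k$ the bounds $n-1$ and $\min(2k,n-1)$ on the number of unitons are the best possible.
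\end{thm}

\subsection{Lattices.}

We use Segal's description of unitons \cite{Seg}. Let $H_+=\C[[\lambda]]^n$. Let $\caH_+$ be the sheaf on $T$ of formal power series in $\lambda$, with smooth $\C^n$-valued coefficients, which are killed by $\bar D$. Solving order by order shows that over a disc it is free of rank $n$ over $\caO_T[[\lambda]]$. We have $\caH_+/\lambda\caH_+=E$, and $D$ acts on $\caH=\caH_+[\lambda^{-1}]$.

By a \emph{lattice} we mean an $\caO_T[[\lambda]]$-module $V$, with $\lambda^m\caH_+\subset V\subset\lambda^{-m}\caH_+$ for some $m$, such that $V/\lambda^m\caH_+$ is a subbundle of $\lambda^{-m}\caH_+/\lambda^m\caH_+$ and $\lambda DV\subset V$. Its fibres are $\C[[\lambda]]$-modules $V(z)\subset\C((\lambda))^n$.

By \cite[Ch.~8]{PS} we have $V(z)=p(z)H_+$ for a unique Laurent polynomial $p(z)$ with $p^\dagger p=I$ and $p|_{\lambda=1}=I$. Its columns span the orthogonal complement $V(z)\ominus\lambda V(z)$, and it is smooth in $z$. The operators $p^{-1}\bar Dp$ and $\lambda p^{-1}Dp$ have no pole at $\lambda=0$. As in proposition \ref{pp:construct}, it follows that $p^{-1}Dp$ and $p^{-1}\bar Dp$ are the operators (\ref{eq:D}) of a harmonic map, namely
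\[
\varphi_V=\varphi\,p|_{\lambda=-1}.
\]
Its bundle $E$ is isomorphic to $V/\lambda V$, and we call $V$ \emph{semistable} when this bundle is. The unitons $\alpha$ for $\varphi_V$ correspond to the lattices $V'$ with $\lambda V\subset V'\subset V$, by $\alpha=V'/\lambda V$. The loop for $V'$ is $p(\pi_\alpha+\lambda\pi_\alpha^\perp)$, so adding $\alpha$ gives $\varphi_{V'}$.

The next lemma is Valli's argument \cite{Val1,Val2}.

\begin{lem}\label{lem:valli}
There is a semistable lattice $V$ for which the matrices $A$ of $\varphi_V$ and of $\varphi$ have the same characteristic polynomial.
\end{lem}
{\bf Proof.} Let $\alpha$ be a uniton and $\beta=\pi_\alpha^\perp\partial\pi_\alpha$ its second fundamental form. Conjugating $D$ by $\pi_\alpha+\lambda\pi_\alpha^\perp$ shows that, with respect to $\alpha\oplus\alpha^\perp$, adding $\alpha$ replaces
\[
A=\begin{pmatrix}A_{11}&A_{12}\\0&A_{22}\end{pmatrix}\quad\hbox{by}\quad
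\tilde A=\begin{pmatrix}A_{11}&0\\-\beta&A_{22}\end{pmatrix}.
\]
The characteristic polynomial is unchanged. The Chern connection of $E$ has curvature $[A,A^*]dz\wedge d\bar z$, so the Chern--Weil formula gives
\[
\pi\deg\alpha=\int_T(|A_{12}|^2-|\beta|^2)\,dx\,dy=\int_T(|A|^2-|\tilde A|^2)\,dx\,dy.
\]
If $E$ is not semistable, the first step of its Harder--Narasimhan filtration has positive degree and is preserved by every endomorphism. It is therefore a uniton, and adding it lowers $\int|A|^2$ by at least $\pi$. This can happen only finitely often. $\Box$

\smallskip
Apply lemma \ref{lem:normal} to this $\varphi_V$, and put $\hat g=gp^{-1}$ and $S=\lambda^{-1}C$. Then
\begin{equation}\label{eq:formal}
\hat gD\hat g^{-1}=\partial+S,\qquad \hat g\bar D\hat g^{-1}=\db+B,
\end{equation}
and $C(0)$ has the characteristic polynomial of $-A$.

\begin{lem}\label{lem:constant}
A lattice $V'$ is semistable if and only if $\hat g(z)V'(z)$ is independent of $z$. Consequently there is a smallest semistable lattice $V^+$ containing $\caH_+$.
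\end{lem}
{\bf Proof.} If $\hat gV'$ is constant then $\partial$ induces a holomorphic connection on $V'/\lambda V'$. Conversely, let $V'=p'H_+$ be semistable, and let lemma \ref{lem:normal} give $g',B',C'$ for $\varphi_{V'}$. The Laurent series $u=\hat gp'g'^{-1}$ satisfies $\db u+Bu-uB'=0$ on $T$. For non-zero $k\in\kappa\Gamma$ the operator $x\mapsto kx+Bx-xB'$ is invertible at $\lambda=0$, hence over $\C[[\lambda]]$. So $u$ is constant, and so is $\hat gV'=uH_+$.

It follows that the intersection of two semistable lattices is another. Some semistable lattice $\lambda^{-m}V$ contains $\caH_+$, and we take $V^+$ to be one for which $V^+/\caH_+$ has least rank. $\Box$

\subsection{The number of unitons.}

We want to show that $V^+\subset\lambda^{-r}\caH_+$, where $r=r(\varphi)$. A connection whose powers have poles of bounded order preserves a lattice, obtained by saturation. This is a classical device \cite{GL}, and it is applied to $D$ in \cite{APW} to characterise finite uniton number. In general the powers of $D$ are unbounded, so we first remove its polar part.

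Set $t^{n!}=\lambda$, so that the eigenvalues $s_1,\ldots,s_n$ of $S$ lie in $\C((t))$. Let $q_j\in t^{-1}\C[t^{-1}]$ be the polar part of $s_j$. For each $q$ among the $q_j$, let $\Pi_q$ be the spectral projection of $S$ for the eigenvalues with polar part $q$. The matrix $Q=\sum_qq\Pi_q$ is Galois invariant, so its entries lie in $\C((\lambda))$. It commutes with $S$ and $B$. Hence
\[
D_0=D-\hat g^{-1}Q\hat g
\]
is a connection on $\caH$ which commutes with $D$.

\begin{prop}\label{pp:estimate}
For all $j\geq0$ we have $D_0^j\caH_+\subset\lambda^{-r}\caH_+$.
\end{prop}
{\bf Proof.} Work over a disc, with field of meromorphic functions $\caM$, and let the columns of $f$ be a basis of $\caH_+$. In this basis $D=\partial+\Theta$, where $\Theta=-\lambda^{-1}A+O(1)$ has holomorphic coefficients and $A$ is written in the induced basis of $E$. By (\ref{eq:formal}) the matrix $R=e^{\bar zB}\hat gf$ has holomorphic coefficients and $\partial+\Theta=R^{-1}(\partial+S)R$. Thus
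\[
D_0^jf=f\sum_qN_{q,j},\qquad N_{q,j}=R^{-1}\Pi_q\bigl[(\partial+S-q)^jR\bigr],
\]
where the square brackets mean that the operator is applied to $R$. Write $\pol$ for the order of the pole in $\lambda$, so that $\pol\lambda^{-\mu}=\mu$. For a matrix take the maximum over its entries, and put $\pol^+=\max(0,\pol)$. By the Leibniz rule it suffices to prove $\pol N_{q,j}\leq r$.

Let $\caD=\caM((\partial^{-1}))((t))$ be the skew field of Laurent series in the central variable $t$ whose coefficients are formal pseudo-differential operators. For any $q\in t^{-1}\C[t^{-1}]$ consider the matrix
\[
P_q=\partial+\Theta-q=R^{-1}(\partial+S-q)R
\]
over $\caD$. It is conjugate to a triangular matrix with diagonal entries $\partial+s_j-q$, so it is invertible. We will find the $N_{q,j}$ among the coefficients of $P_q^{-1}$, and then bound $\pol P_q^{-1}$.

\smallskip
\emph{Step 1.} Let $q$ be one of the $q_j$. For $q'\neq q$, every eigenvalue of $S-q$ on the image of $\Pi_{q'}$ has a pole. There the inverse of $\partial+S-q$ is the $t$-adically convergent series $\sum_j(-\partial)^j(S-q)^{-j-1}$. This contains no negative powers of $\partial$, even after conjugation by $R$. On the image of $\Pi_q$ the eigenvalues of $S-q$ have no pole, so by Cayley--Hamilton its powers have poles of bounded order. Therefore the right side of
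\[
\Pi_q(\partial+S-q)^{-1}R=\sum_{j\geq0}(-1)^j\Pi_q\bigl[(\partial+S-q)^jR\bigr]\partial^{-j-1}
\]
has entries in $\caD$. The identity follows by multiplying on the left by $\partial+S-q$, when the sum telescopes. So $(-1)^jN_{q,j}$ is the coefficient of $\partial^{-j-1}$ in $P_q^{-1}$, and
\[
\pol N_{q,j}\leq\pol P_q^{-1}.
\]

\emph{Step 2.} By row and column operations over the valuation ring of $\caD$, any $P_q$ can be brought to the form $\mathrm{diag}(\lambda^{-d_1},\ldots,\lambda^{-d_n})$ with $d_1\geq\cdots\geq d_n$. Then $\pol P_q^{-1}=-d_n$. The sum of the $d_i$ is the pole order of the Dieudonn\'e determinant, which is invariant under conjugation. The triangular form therefore gives
\begin{equation}\label{eq:det}
d_1+\cdots+d_n=\sum_j\pol^+(q_j-q).
\end{equation}
Suppose $q=-a\lambda^{-1}+\tilde q$, where $a$ is an eigenvalue of $A$ and $\mu=\pol^+\tilde q<1$. Every $q_j$ has this form, and each $a$ occurs for exactly $n_a$ values of $j$. Now $P_q$ is the sum of $\lambda^{-1}(a-A)$ and a matrix with pole of order at most $\mu$. After row operations over $\caM$ only $n-n_a+r_a$ rows of $a-A$ are non-zero. Hence
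\begin{equation}\label{eq:divisors}
d_i\leq1\ \hbox{ for all }i,\qquad d_i\leq\mu\ \hbox{ for }i>n-n_a+r_a.
\end{equation}
Taking $\tilde q=0$ in (\ref{eq:det}) and (\ref{eq:divisors}), and cancelling the contribution $n-n_a$ of the other eigenvalues, we obtain
\begin{equation}\label{eq:irregular}
\sum\pol^+(q_j+a\lambda^{-1})\leq r_a,
\end{equation}
where the sum is over the $n_a$ indices belonging to $a$.

\smallskip
\emph{Step 3.} Now let $q=-a\lambda^{-1}+\tilde q$ be one of the $q_j$, and let $l$ be the number of $j$ with $\pol^+(q_j-q)<\mu$. Since $r_a\leq n_a-1$, (\ref{eq:divisors}) and (\ref{eq:det}) give
\begin{align*}
d_1+\cdots+d_{n-1}&\leq(n-n_a+r_a)+(n_a-r_a-1)\mu,\\
d_1+\cdots+d_n&\geq(n-n_a)+(n_a-l)\mu.
\end{align*}
Subtracting,
\[
\pol P_q^{-1}\leq r_a+(l-r_a-1)\mu.
\]
If $\mu=0$ we are done. Otherwise write $\mu=u/v$ in lowest terms. Then $l$ counts the $j$ for which $q_j+a\lambda^{-1}$ has the same leading term as $\tilde q$. The Galois group of $\C((t))$ over $\C((\lambda))$ permutes the $q_j$, and gives this leading term $v$ distinct conjugates. So at least $lv$ of the terms in (\ref{eq:irregular}) equal $\mu$, and $l\leq lu=lv\mu\leq r_a$. In either case $\pol P_q^{-1}\leq r_a\leq r$. $\Box$

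\medskip\noindent
{\bf Proof of Theorem \ref{th:unitons}.} Using proposition \ref{pp:estimate}, let $V'/\caH_+$ be the smallest subbundle of $\lambda^{-r}\caH_+/\caH_+$ containing the images of all the $D_0^j\caH_+$. Off a finite set it is spanned by them. There $V'$ is preserved by $\lambda$ and $D_0$, and also by $\lambda D$, which commutes with $D_0$ and preserves $\caH_+$. By continuity this holds everywhere. So $V'$ is a lattice and $D_0$ induces a holomorphic connection on $V'/\lambda V'$. Thus $V'$ is semistable, and $V^+\subset V'\subset\lambda^{-r}\caH_+$.

For $0\leq j\leq r$ define $V_j$ to be $V^+\cap\lambda^{-j}\caH_+$, the intersection being taken as sheaves. An intersection of saturated subsheaves is saturated, so these are lattices. We have $V_0=\caH_+$, $V_r=V^+$ and $\lambda V_{j+1}\subset V_j\subset V_{j+1}$. Hence $\varphi$ is obtained by adding $r$ unitons to $\varphi_{V^+}$, which is of finite type by theorem \ref{th:finite}.

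Suppose $\varphi$ takes values in $\Gr$. Then $\varphi^2=I$ and $A$ interchanges the two eigenspaces of $\varphi$, so $A$ has rank at most $2k$. This rank bounds $r_0$, and it bounds $n_a$ for $a\neq0$, so $r\leq2k$. Since $A\varphi=-\varphi A$, the involution $s(\lambda)\mapsto\varphi s(-\lambda)$ commutes with $D$ and $\bar D$. It preserves $\caH_+$ and permutes the semistable lattices, so it preserves $V^+$ and each $V_j$. If $V_j=pH_+$ this means $\varphi p(-\lambda)=p(\lambda)u$ with $u$ independent of $\lambda$. Setting $\lambda=1$ gives $u=\varphi_{V_j}$. Setting $\lambda=-1$ gives $\varphi=p(-1)u$, so $u^2=\varphi p(-1)u=I$. Thus $\varphi_{V_j}$ takes values in a Grassmannian.

It remains to prove sharpness. Let $f_0\subset\cdots\subset f_l=\C^{l+1}$ be the osculating flag of a linearly full holomorphic map $T\to\CP^l$. Then
\[
V=f_0+\lambda f_1+\cdots+\lambda^{l-1}f_{l-1}+\lambda^lH_+
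\]
is a lattice for the constant map $I$. The $-1$-eigenspace of the involution $\varphi_V$ is the sum of the lines $f_j\ominus f_{j-1}$ for odd $j$, and has dimension $\lceil l/2\rceil$. If $\varphi_V$ is obtained from a map of finite type by adding $m$ unitons, there is a semistable lattice $V'$ with $\lambda^mV'\subset V\subset V'$. By lemma \ref{lem:constant}, with $\hat g=I$, $V'$ is constant. It contains every $f_0(z)$, so it contains $\C^{l+1}$, and this forces $m\geq l$. The argument is unaffected if we extend $\varphi_V$ by the identity on $\C^{n-l-1}$. Take $l=n-1$ for $U_n$. For $\Gr$ take $l=\min(2k,n-1)$ and the map $-\varphi_V$. $\Box$

\smallskip\noindent
{\em Remarks.} 1. The map of finite type $\varphi_{V^+}$ is canonically attached to $\varphi$.

\noindent
2. Lemma \ref{lem:constant} for the constant map shows that a torus in $U_n$ which is both of finite type and of finite uniton number is constant. For Grassmannians this was proved in \cite{PW}.

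\section{The factorisation of an arbitrary harmonic torus.}

Take spectral data and $m\geq0$ for which $\gamma:\C\to J(X_m)$ is trivial on $\Gamma$. Proposition \ref{pp:construct} gives a harmonic torus $\varphi_0=\psi_{-1}\circ\gamma$, and a matrix $g$ which is periodic modulo $\lambda^m$. Let $\lambda$, $B$ and $C$ act on $\C^{nm}=H_+/\lambda^mH_+$. Call a holomorphic subbundle $W$ of the resulting rank $nm$ bundle $E_B$ \emph{admissible} if it is preserved by $\lambda$ and $\lambda\partial+C$. By (\ref{eq:normal}) the formula
\begin{equation}\label{eq:W}
V(z)=g(z)^{-1}W(z)+\lambda^mH_+
\end{equation}
is a bijection between admissible subbundles and the lattices for $\varphi_0$ with $\lambda^m\caH_+\subset V\subset\caH_+$. Each of them gives a harmonic torus $(\varphi_0)_V$.

\begin{thm}\label{th:factor}
Let $\varphi:T\to U_n$ be any harmonic map.

\noindent
(i) Up to left translation, $\varphi$ arises in this way from spectral data and an admissible subbundle, with $m\leq r(\varphi)\leq n-1$.

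\noindent
(ii) There is a reduced connected complete curve with generalised Jacobian $J$, a continuous homomorphism $\tilde\gamma:T\to J$, and a rational map $\psi$ from $J$ to $GL_n(\C)$, regular at every point of $\tilde\gamma(T)$, such that $\varphi=\psi\circ\tilde\gamma$. One can take
\[
J=J(X_m)\times J(T')\times J(\overline{T'}),
\]
where $T'$ is a singularisation of $T$ and $\overline{T'}$ is its complex conjugate. When $\varphi$ is of finite type one can take $J=J(X_0)$.
\end{thm}
{\bf Proof.} By theorem \ref{th:unitons}, $\varphi=(\varphi_0)_V$ where $\varphi_0$ is of finite type and $\lambda^m\caH_+\subset V\subset\caH_+$ with $m=r(\varphi)$. After a left translation $\varphi_0(0)=I$. Theorem \ref{th:finite} and proposition \ref{pp:curve} provide spectral data for $\varphi_0$, which proves (i). The last sentence of (ii) is theorem \ref{th:finite}.

For the rest of (ii), let $Y$ be the projective variety of $\lambda$-invariant subspaces of $\C^{nm}$ with the dimension of $W(z)$. We regard its points as modules between $\lambda^mH_+$ and $H_+$. Conjugation of coefficients, $V\mapsto\bar V$, is a real structure on $Y$. We first express $p|_{\lambda=-1}$ algebraically in terms of $V$ and $\bar V$.

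Identify $H_+/\lambda^{m+1}H_+$ with the polynomials of degree at most $m$, and give it the complex bilinear form $\sum_ju_j^tv_j$. Consider the pairs $(V,V')\in Y\times Y$ for which $V\cap(\lambda V')^\perp$ has its least possible dimension $n$, and the evaluations $e_{\pm1}$ at $\lambda=\pm1$ are isomorphisms from it to $\C^n$. These pairs form a Zariski open set, on which $\Psi(V,V')=e_{-1}e_1^{-1}$ is regular. When $V'=\bar V$ the intersection is $V\ominus\lambda V$, which is spanned by the columns of $p$. So the open set contains every $(V,\bar V)$, and $\Psi(V,\bar V)=p|_{\lambda=-1}$.

The eigenvalues of $B$ on $\C^{nm}$ are those of $B(0)$, and lie in $\Delta$. By lemma \ref{lem:elliptic}, $W=w\circ\gamma'$ for a morphism $w$ on $J(T')$. It takes values in $Y$ because $B$ commutes with $\lambda$. Conjugating, $\bar W=\bar w\circ\bar\gamma'$ for a morphism $\bar w:J(\overline{T'})\to Y$ and a homomorphism $\bar\gamma':T\to J(\overline{T'})$. By proposition \ref{pp:construct}, modulo $\lambda^m$ we have $g=\psi_0\circ\gamma$ and $\bar g^{-1}=\chi\circ\gamma$, where $\chi$ is the transpose of $\psi_\infty$ with $\lambda^{-1}$ replaced by $\lambda$. Define $\tilde\gamma=(\gamma,\gamma',\bar\gamma')$ and
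\[
\psi(L,x,y)=\psi_{-1}(L)\,\Psi\bigl(\psi_0(L)^{-1}w(x),\ \chi(L)\bar w(y)\bigr).
\]
At $\tilde\gamma(z)$ we have $L\in U$, and by (\ref{eq:W}) the argument of $\Psi$ is $(V(z),\overline{V(z)})$. So $\psi$ is regular there and takes the value $\varphi(z)$. Finally, $J$ is the generalised Jacobian of the curve formed by joining $X_m$, $T'$ and $\overline{T'}$ in a chain at two nodes. $\Box$

\smallskip\noindent
{\em Remarks.} 1. Finding the admissible subbundles involves no differential equations. The matrix
\[
\exp\bigl(-(\bar z+\eta z/\kappa)B\bigr)\,\sigma(z+B/\kappa)\,\sigma(z)^{-1}
\]
is periodic, generically invertible and killed by $\db+B$ away from its poles. So the meromorphic sections of $E_B$ are its products with vectors of elliptic functions. Choose any finite set of these, take the span of their images under all monomials in $\lambda$ and $\lambda\partial+C$, and extend across the zeroes and poles. The result is admissible, and every admissible subbundle arises in this way.

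\noindent
2. As in the rank one theory, the closing condition $\gamma(\Gamma)=1$ is a transcendental restriction on the spectral data, and we have not tried to solve it. Also, when $\varphi$ takes values in a subgroup $G\subset U_n$, theorem \ref{th:unitons} uses unitons in $U_n$. We do not claim that the intermediate maps can be kept inside $G$.

\end{document}
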